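\documentclass[12pt,leqno]{article}
\usepackage{amsfonts,amsthm,amsmath}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Xo}{\mathcal{X}^{\mathrm{o}}}
\newcommand{\Xe}{\mathcal{X}^{\mathrm{e}}}
\newcommand{\XX}{\mathcal{X}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\mass}{mass}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{The threshold for $k$-frames of unimodular lattices
and random self-dual $\ZZ_k$-codes}
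\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine, up to a constant factor, how large $k$ must be for a
typical unimodular lattice to contain a $k$-frame.
In dimension $n \equiv 0 \pmod 8$, almost every unimodular lattice
contains a $k$-frame if $k \ge Kn^2$, where $K$ is an absolute constant
and $k$ is even for even lattices.
Almost none does if $k \le n^2/800$.
The same holds for odd $k$ in dimension $n \equiv 4 \pmod 8$.
The proof rests on a density theorem of Sarnak--Xue type which is uniform
in the dimension. This theorem also shows that Kneser's $p$-neighbor walk
from $\ZZ^n$ or $D_n^+$ has a cutoff after $\frac{n}{4}\log_p n$ steps.
\end{abstract}

\section{Introduction}

A $k$-frame of a unimodular lattice $L$ in dimension $n$ consists of $n$
mutually orthogonal vectors of norm $k$ in $L$.
To find one is to obtain $L$ from a self-dual $\ZZ_k$-code by
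Construction~A, and so one would like to know which $k$ occur.
The answer is known for some individual lattices.
The Leech lattice has frames of all even norms from $4$
on~\cite{Chapman,GH}, and the odd Leech lattice has frames of all norms
from $3$ on~\cite{Miezaki}.
Harada and Miezaki~\cite{HM} studied extremal even lattices in dimensions
up to $72$.
Harada~\cite{Harada} gave odd lattices $L$ in dimensions
$12,16,20,28,32$ and $36$ which contain a $k$-frame for every
$k \ge \min(L)$.
The frames in these papers come from explicit matrices and from computer
calculations.

In this paper, we consider all large dimensions divisible by $4$, and we
weight lattices as in the mass formula.
We prove that the threshold for the existence of a $k$-frame has order
$n^2$.
If $k \ge Kn^2$, then the lattices without a $k$-frame have proportion at
most $n^{-n/7}$ (Theorem~\ref{thm:main}).
Here $k$ is even for even lattices, and we assume that $k$ is odd when
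$n \equiv 4 \pmod 8$.
If $k \le (1-\varepsilon)n^2/(4\pi^2e^3)$, then almost no lattice has a
$k$-frame (Theorem~\ref{thm:non}).
In particular, the condition $k \ge \min(L)$ is far from sufficient in
general, since $\min(L)=O(n)$.
For odd squarefree $k \ge Kn^2$, we show more: Construction~A takes a
random self-dual $\ZZ_k$-code to a random odd unimodular lattice
(Corollary~\ref{cor:random}).
We also find, asymptotically, the number of steps after which Kneser's
neighbor method produces a random lattice (Theorem~\ref{thm:kneser}).

For fixed $n$, statements of this kind follow from the equidistribution of
Hecke points~\cite{COU}.
The closest earlier work is that of Chenevier~\cite{Ch}, who treats the
$p$-neighbors of a fixed lattice as $p \to \infty$.
These arguments use a spectral gap, which alone gives only a bound of the
form $k \ge n^{O(n)}$.
To reach $n^2$, we bound the total weight at $\ZZ^n$ or $D_n^+$ of the
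eigenforms with large Hecke eigenvalues (Theorem~\ref{thm:density}).
Bounds of this type go back to Sarnak and Xue~\cite{SX}.
For a fixed group and growing level, they are known to give optimal
mixing (see~\cite{EGG} and the references there).
Here the level is fixed and the group grows.
We dominate one Hecke operator by a smooth positive sum of Hecke
operators, and use the analytic continuation of $L$-functions to find
cancellation in that sum.
This use of positivity is in the spirit of Duke and Iwaniec~\cite{DI}.
The poles of the $L$-functions are controlled by theta series, through a
variant of Arthur's truncation operator.

The paper is organized as follows.
Section~\ref{sec:pre} fixes notation and states the results that we quote.
Among them is Arthur's classification~\cite{Arthur}, whose remaining
hypotheses are supplied by~\cite{AGIKMS,HD}.
In Section~\ref{sec:theta}, we estimate the cuspidal part of the theta
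series of $D_n^+$.
In Section~\ref{sec:density}, we prove the density theorem.
Section~\ref{sec:main} contains the results on frames, codes and
neighbors, followed by remarks on what remains open.

\section{Preliminaries}\label{sec:pre}

Throughout, $n$ is a sufficiently large multiple of $4$ and $\kappa=n/2$.
The constants $K,K_0,K_1,\ldots$ and all implied constants are absolute.
We write $Y[v]=v^TYv$.

\subsection{Unimodular lattices}

Let $\Xo_n$ be the set of isomorphism classes of odd unimodular lattices in
dimension $n$. If $8 \mid n$, let $\Xe_n$ be the corresponding set for even
lattices. The letter $\XX$ denotes either set. Put
\[
\mass(\XX)=\sum_{L\in\XX}\frac{1}{|\Aut(L)|},\qquad
\mu(L)=\frac{1}{|\Aut(L)|\mass(\XX)} .
\]
Norms and inner products of functions on $\XX$ refer to the probability
measure $\mu$.
By the mass formula~\cite[Chap.~16]{SPLAG}, $\mass(\XX)$ equals
$|B_\kappa|\prod_{j<\kappa}|B_{2j}|/(4j)$ up to a factor $e^{O(n)}$, where
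the $B_j$ are the Bernoulli numbers. Hence
\begin{equation}\label{eq:mass}
\log\mass(\XX)=\frac{n^2}{4}\log\frac{n}{2\pi e^{3/2}}+O(n\log n).
\end{equation}
Moreover, if $n'\in\{n,n+4\}$ is divisible by $8$, then
\begin{equation}\label{eq:ratio}
\mass(\Xo_n)\le e^{O(n)}\,n^{-(n'-n)n/2}\mass(\Xe_{n'}).
\end{equation}

The \emph{base lattice} $L_\XX$ is $\ZZ^n$ in the odd case and $D_n^+$ in
the even case. We denote by $\delta$ the function on $\XX$ which equals
$1/\mu(L_\XX)$ at $L_\XX$ and vanishes elsewhere.

\subsection{Construction A and $k$-frames}

For a self-dual $\ZZ_k$-code $C$ of length $n$, the lattice
\[
A_k(C)=\tfrac{1}{\sqrt k}\{x\in\ZZ^n \mid x \bmod k\in C\}
\]
is unimodular. These are precisely the unimodular lattices containing
$\sqrt k\,\ZZ^n$. Thus $L$ has a $k$-frame if and only if $L\cong A_k(C)$
for some $C$. Note that $D_n^+$ has a $2$-frame.

\begin{lem}[{\cite[Lemma~5.1]{Chapman}}]\label{lem:chapman}
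In a dimension divisible by $4$, a lattice with a $k$-frame has a
$km$-frame for every positive integer $m$.
\end{lem}

\begin{lem}\label{lem:count}
There are at most $k^{n^2/8+n}$ self-dual $\ZZ_k$-codes of length $n$.
\end{lem}
\begin{proof}
Let $k=pk'$ with $p$ prime, and let $L\supset\sqrt k\,\ZZ^n$ be unimodular.
The lattice $N=\sqrt{k'}\,\ZZ^n+\sqrt p\,L$ is integral.
By Lemma~\ref{lem:chapman}, there is a unimodular lattice
$L_1\supset\sqrt{k'}\,\ZZ^n$.
Then $L'=N+(L_1\cap N^*)$ is unimodular, and it contains
$\sqrt{k'}\,\ZZ^n$ and $\sqrt p\,L$.
Given $L'$, the lattice $L$ is determined by the self-dual subspace
$\sqrt p\,L/pL'$ of $L'/pL'$.
There are at most $\prod_{j=1}^{\kappa}(1+p^j)\le p^{n^2/8+n}$ such
subspaces, and the result follows by induction.
\end{proof}

\subsection{Gaussian sums and deep sublattices}

Let $N$ be any Euclidean lattice, of rank $r$.
We write $\vol N$ for its covolume, with $\vol\{0\}=1$, and we put
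$\rho_s(N)=\sum_{x\in N}e^{-\pi|x|^2/s^2}$.
Quotients by primitive sublattices are identified with orthogonal
projections. We call $N$ \emph{weakly stable} if all its sublattices have
volume at least $1$, and \emph{stable} if in addition $\vol N=1$.

\begin{lem}\label{lem:rho}
If $N$ is weakly stable, then $\rho_3(N)\le e^{O(r)}$.
\end{lem}
\begin{proof}
Regev and Stephens-Davidowitz~\cite[Section~6]{RSD} bound the covering
radius of a stable lattice by $O(\sqrt r)$ times the largest isotropic
constant of a convex body in dimension at most $r$.
That constant is bounded, by Klartag and Lehec~\cite{KL}.
Integrating the inequality $\rho_1(N+x)\ge e^{-\pi|x|^2}\rho_1(N)$ over the
Voronoi cell, we obtain $\rho_1(N)\le e^{O(r)}$ for stable $N$.
A weakly stable lattice has a filtration whose quotients are stable
lattices dilated by factors at least $1$, and
$\rho_1(N)\le\rho_1(N')\rho_1(N/N')$ for primitive $N'$
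\cite[Section~2]{RSD}.
Finally, $\rho_3(N)\le3^r\rho_1(N)$ by Poisson summation.
\end{proof}

We call a primitive sublattice $\Delta\subset N$ \emph{deep} if every
proper sublattice of $\Delta$ has larger volume than $\Delta$.
The zero sublattice is deep, and there are finitely many deep sublattices.
Among the sublattices of least volume, let $N^\sharp$ be one of least rank.
It is deep, and both $N/N^\sharp$ and $(N^\sharp)^*$ are weakly stable.
The standard inequality
\begin{equation}\label{eq:submod}
\vol(\Delta\cap\Delta')\vol(\Delta+\Delta')\le\vol(\Delta)\vol(\Delta')
\end{equation}
shows that $N^\sharp$ contains every deep sublattice $\Delta$, since
otherwise $\Delta+N^\sharp$ would have smaller volume than $N^\sharp$.
In particular, $N^\sharp$ is unique.
If $N^\sharp=0$, then $\vol N\ge1$.

\subsection{Hecke operators}

We refer to~\cite{CL} for the general theory.
A prime is \emph{good} if it is odd or if $\XX=\Xe_n$.
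The Hecke operators of the orthogonal group at good primes act on functions
on $\XX$ by kernels: $(T\varphi)(L)=\sum_MT(L,M)\varphi(M)$.
Here $M\subset L\otimes\QQ$ runs over the lattices in the genus of $L$ that
agree with $L$ at any prime which is not good.
These operators commute and are self-adjoint.
Fix an orthonormal basis of real eigenforms $f$ containing the constant
function $1$, and put
\[
w_f=f(L_\XX)^2 .
\]
By (\ref{eq:mass}), we have $\sum_fw_f=1/\mu(L_\XX)\le n^{n^2/4}$.
If $T$ has eigenvalues $\lambda_f$, then
\begin{equation}\label{eq:trace}
\sum_fw_f\lambda_f^2=\|T\delta\|^2
=\mass(\XX)\sum_{\gamma\in O(L_\XX\otimes\QQ)}T^2(L_\XX,\gamma L_\XX).
\end{equation}

Let $c_p(f)$ be the Satake parameter of $f$, viewed as a semisimple
$n\times n$ matrix, and let
\[
L(s,f)=\prod_{p\text{ good}}\det(1-c_p(f)p^{-s})^{-1}=\sum_ha_f(h)h^{-s}.
\]
Define $\beta_n$ by
$\sum_m\beta_n(m)m^{-s}=\prod_{j=0}^{\kappa-1}\zeta(2s-2j)$, with
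$\beta_n=0$ outside the integers.
For a product $h$ of good primes, the operator with kernel
\begin{equation}\label{eq:B}
B_n(h)(L,M)=h^{1-\kappa}\beta_n\bigl(h/|L:L\cap M|\bigr)
\end{equation}
has eigenvalue $a_f(h)$ on $f$.
This is the unramified identity of the doubling method (see~\cite{MS}).
The kernel is non-negative, and $\beta_n(m)$ is nondecreasing in $n$.
For $h=p$, the operator is a multiple of the $p$-neighbor operator, and its
eigenvalue is $\tr c_p(f)$.

For good $p$, let $(T_p\varphi)(L)$ be the average of $\varphi(M)$ over the
unimodular lattices $M\supset\sqrt p\,L$ of the same parity as $L$.
These operators are self-adjoint and commute with one another.
They correspond to the sum of the two half-spin representations
(see~\cite[Chap.~6]{CL}), so that
\begin{equation}\label{eq:spin}
T_p^2f=\frac{\det(1+c_p(f))}{\det(1+c_p(1))}\,f .
\end{equation}
We put $T_k=\prod_pT_p^{v_p(k)}$ for a product $k$ of good primes.

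\begin{thm}[Arthur, Ta\"{\i}bi]\label{thm:arthur}
To each $f$ there is attached a formal sum $\psi(f)=\bigoplus_i\pi_i[d_i]$.
Here $\pi_i$ is a self-dual cuspidal representation of $\GL_{n_i}$ over
$\QQ$, $\sum_in_id_i=n$, and $d_i$ is odd if $n_i=1$.
For every good $p$, the $\pi_i$ are unramified at $p$, and the eigenvalues
of $c_p(f)$ are the numbers
\[
\alpha p^{l},\qquad
l=\tfrac{d_i-1}{2},\tfrac{d_i-3}{2},\ldots,\tfrac{1-d_i}{2},
\]
where $\alpha$ runs over the eigenvalues of $c_p(\pi_i)$.
If $\XX=\Xe_n$, then at most one summand has $\pi_i=1$ and $d_i>1$, and
each $L(s,\pi_i)$ has gamma factors among $\Gamma_\RR(s)$,
$\Gamma_\RR(s+1)$ and $\Gamma_\CC(s+w)$ with $0<w<\kappa$, $2w\in\ZZ$.
\end{thm}

See~\cite{Arthur,Taibi}, \cite[Chap.~8]{CL} and the appendix of~\cite{Ch}.
For $\Xo_n$, we need the statement at every odd prime, not only at almost
all. This is obtained by passing to the first nonzero theta lift of $f$.
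That lift is a cusp form on a split symplectic group, unramified at odd
primes, and its Satake parameters differ from those of $f$ by one summand
$1[d]$~\cite{Rallis}.

We have $p^{-1/2}<|\alpha|<p^{1/2}$ by Jacquet and Shalika~\cite{JS}.
Put
\[
d(f)=\max_id_i .
\]
The constant function has $\psi(1)=1[n-1]\oplus1[1]$.
If $d(f)>\kappa$, then the largest summand is $\chi[d(f)]$ for a character
$\chi$ with $\chi^2=1$, unramified at good primes, and $d(f)$ is odd.
If $d(f)=n-1$, then $c_p(f)=c_p(1)$ for $p\equiv1\pmod 8$.
In this case $f=1$, since the $p$-neighbor graph of $\XX$ is connected by
Kneser's theorem.

\subsection{Theta series}

In this subsection, $\XX=\Xe_n$.
Let $\theta_L^{(g)}$ be the Siegel theta series of degree $g$ of $L$.
It has weight $\kappa$ for $\Sp_{2g}(\ZZ)$. Put
$\Theta_gf=\sum_L\mu(L)f(L)\theta_L^{(g)}$.
The kernels of the maps $\Theta_g$ decrease to zero and are stable under
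the Hecke operators.
We may therefore choose our basis so that each $f$ lies in
$\ker\Theta_{g-1}\cap(\ker\Theta_g)^\perp$ for some $g=\deg f$.
Then $F_f=\Theta_gf$ is a cusp form.
The Petersson product is taken with the measure
$d\omega=\det Y^{-g-1}dX\,dY$ on the Siegel space $\HH_g$.
We use three known results, in which $g\le\kappa-2$.

\begin{itemize}
\item[(T1)] If $\deg f=g$, then $F_f$ is an eigenform with
$\psi(f)=\psi(F_f)\oplus1[n-2g-1]$ (\cite{Rallis}, \cite[Chap.~7]{CL}).
Thus its standard $L$-function $L(s,F_f)$ is the product of the
$L$-functions of the other summands of $\psi(f)$.

\item[(T2)] Every cuspidal eigenform $F$ of weight $\kappa$ and degree
$g\ge1$ satisfies
\[
\sum_L\mu(L)\langle F,\theta_L^{(g)}\rangle\,\theta_L^{(g)}
=\gamma_{n,g}\,L(\kappa-g,F)\,F
\]
(\cite{Boe}; see~\cite{KR} for the Siegel--Weil formula in this range).
Up to sign and to powers of $2$ and $\pi$ with exponents $O(gn)$,
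\[
\gamma_{n,g}=\frac{1}{\zeta(\kappa)\prod_{i=1}^{g}\zeta(n-2i)}
\prod_{i=0}^{g-1}\frac{\Gamma(\kappa-(g+1+i)/2)}{\Gamma(\kappa-i/2)} .
\]
In particular, $|\gamma_{n,g}|\ge e^{-O(gn)}n^{-g^2/2}$.

\item[(T3)] If $L(s,f)$ has a pole at $s=\kappa-g$, then $\deg f\le g$.
\end{itemize}

Statement (T3) is the classical form of~\cite[Theorem~1.1]{GJS}.
That theorem says that the representation $\sigma$ generated by $f$ has a
nonzero theta lift to $\Sp_{2g}$ after twisting by a product of local
determinant characters.
Each $\sigma_v$ is spherical or trivial, so it occurs in $\Sp_{2\kappa}$.
By the conservation relation~\cite{SZ}, $\sigma_v\otimes\det$ does not
occur in $\Sp_{2g}$. Hence the twist is trivial.
The vectors of the Weil representation fixed by the maximal compact
subgroup of the orthogonal group are generated under the symplectic group
by the standard Schwartz function~\cite{Howe}. Hence $\Theta_gf\ne0$.

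\section{The theta series of $D_n^+$}\label{sec:theta}

In this section, $8\mid n$, $1\le g\le\kappa-2$, and $\theta$ is the theta
series of degree $g$ of $D_n^+$.
The function $\theta$ is not square-integrable.
We replace it by a square-integrable function with the same cuspidal part.

For $Z=X+iY\in\HH_g$, let $\Gamma_Z$ be $\ZZ^{2g}$ with the standard
symplectic form and the norm $Y[a]+Y^{-1}[b+Xa]$.
The group $\Sp_{2g}(\ZZ)$ permutes these Euclidean lattices, and it is
transitive on the primitive isotropic sublattices of each rank.
Let $\Delta_j=\{(0,b)\mid b\in\ZZ^j\oplus0\}$, and write $Z$ in blocks
$Z_1,Z_{12},Z_2$ with $Z_1$ of size $j$.
Then $\Delta_j^*$ has Gram matrix $Y'=Y_1-Y_{12}Y_2^{-1}Y_{12}^T$, and
$\Delta_j^\perp/\Delta_j\cong\Gamma_{Z_2}$.
Here $\perp$ refers to the symplectic form.

Every primitive $\Delta\subset\Gamma_Z$ satisfies
$\vol\Delta^\perp=\vol\Delta$.
The primitive hull of $\Delta+\Delta^\perp$ is
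$(\Delta\cap\Delta^\perp)^\perp$, so (\ref{eq:submod}) gives
$\vol(\Delta\cap\Delta^\perp)\le\vol\Delta$.
Hence $\Gamma_Z^\sharp$ is isotropic, and so is every deep sublattice.

Define $\eta(\Delta)$ for deep $\Delta$ by $\eta(0)=1$ and
$\sum_{\Delta'\subset\Delta}\eta(\Delta')=0$ for $\Delta\ne0$, where
$\Delta'$ runs over deep sublattices.
Put $\eta(\Delta)=0$ if $\Delta$ is not deep.
Then $\eta(\Delta)$ depends only on the Euclidean lattice $\Delta$.
For every primitive $N\subset\Gamma_Z$, we have
\begin{equation}\label{eq:moebius}
\sum_{\Delta\subset N}\eta(\Delta)=
\begin{cases}1&\text{if }N^\sharp=0,\\0&\text{otherwise.}\end{cases}
\end{equation}

Let $\theta_\Delta$ be the constant term of $\theta$ along a primitive
isotropic sublattice $\Delta$.
For $\Delta\subset\Delta_g=\ZZ^g$, it is the part of the Fourier series of
$\theta$ whose indices vanish on $\Delta$.
In general, it is defined by transport under $\Sp_{2g}(\ZZ)$.
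The function
\[
\theta^\flat=\sum_\Delta\eta(\Delta)\theta_\Delta
\]
transforms like a modular form of weight $\kappa$.

\begin{lem}\label{lem:trunc}
$\langle\theta^\flat,F\rangle=\langle\theta,F\rangle$ for every cusp form
$F$ of weight $\kappa$.
\end{lem}
\begin{proof}
The term $\Delta=0$ is $\theta$.
On a fundamental domain, the other terms have polynomially bounded absolute
sum, while $F$ decays exponentially.
The terms of rank $j\ge1$ therefore unfold to the integral of
$\eta(\Delta_j)\theta_{\Delta_j}\overline F\det Y^\kappa$ over the quotient
of $\HH_g$ by the stabilizer of $\Delta_j$.
Both $\eta(\Delta_j)$ and $\theta_{\Delta_j}$ are invariant under real
translations of $Z_1$.
The mean of $F$ over these translations is zero.
\end{proof}

Consider pairs $\Delta'\subset\Delta$ of primitive isotropic sublattices.
Let $j$, $s$ and $r=j-s$ be the ranks of $\Delta$, $\Delta'$ and
$\Delta/\Delta'$.
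Let $A$ and $B$ be Gram matrices of $(\Delta')^*$ and $(\Delta/\Delta')^*$.
Put
\[
G(B)=\sum_{x\in M_r(\ZZ),\ \det x\ne0}e^{-\frac\pi4\tr(x^TBx)} .
\]
Empty determinants equal $1$, and so does $G(B)$ for $r=0$.

\begin{lem}\label{lem:point}
For every $Z$,
\[
|\theta^\flat(Z)|^2\det Y^\kappa\le e^{O(gn)}
\sum_{\Delta'\subset\Delta,\ \det A\le1}(\det A\det B)^\kappa\,G(B).
\]
\end{lem}
\begin{proof}
We first note that, for $W=U+iV\in\HH_h$, $c\in\RR^h$ and $z\in\CC^h$,
\begin{equation}\label{eq:onedim}
\det V^{1/2}\Bigl|\sum_{v\in2\ZZ^h+c}e^{\pi iW[v]+2\pi iv^Tz}\Bigr|^2
\le e^{2\pi V^{-1}[\im z]}\rho_3(\Gamma_W).
\end{equation}
Indeed, completing the square reduces this to real $z$.
Expand the left side as a sum over pairs $(v,v+u)$, and apply Poisson
summation in $v$.
The result is at most
$\sum\exp(-\frac\pi2V[u]-\frac\pi2V^{-1}[y+Uu])$, summed over
$u\in2\ZZ^h$ and $y\in\frac12\ZZ^h$. This is at most $\rho_3(\Gamma_W)$.

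By invariance, we may assume that $\Gamma_Z^\sharp=\Delta_j$.
Then $\Gamma_{Z_2}$ and $D=\Delta_j^*$ are weakly stable.
Write $\theta=\sum_x\theta_x$, where $x\colon\Delta_j\to D_n^+$ is given by
the first $j$ vectors of a $g$-tuple and $\theta_x$ is the sum over the
remaining $g-j$ vectors.
The $n$ coordinates $v_1,\ldots,v_n$ of $x$ lie in $\frac12D$.
The lattice $D_n^+$ is a union of $2^n$ cosets of $2\ZZ^n$.
So $\theta_x$ is a sum of $2^{n(g-j)}$ products, each of which has one
factor of the type (\ref{eq:onedim}) for each coordinate, with $W=Z_2$ and
$z=Z_{12}^Tv_i$.
By Lemma~\ref{lem:rho},
\[
|\theta_x|\det Y^{n/4}\le e^{O(gn)}\det(Y')^{n/4}e^{-\pi\sum_i|v_i|^2}.
\]

By (\ref{eq:moebius}), $\theta^\flat$ is the sum of the $\theta_x$ with
$(\ker x)^\sharp=0$.
Let $E$ be the sum of $e^{-\pi\sum|v_i|^2}$ over these $x$.
Since $E\le\rho_2(D)^n\le e^{O(gn)}$, we obtain
\[
|\theta^\flat|^2\det Y^\kappa\le e^{O(gn)}\det(Y')^\kappa E .
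\]
Now group the $x$ according to $\Delta'=\ker x$, and take
$\Delta=\Delta_j$.
Then $\det A=(\vol\Delta')^{-2}\le1$ and $\det Y'=\det A\det B$.
Some $r$ of the vectors $2v_i$ are linearly independent elements of
$(\Delta/\Delta')^*$.
Hence the $x$ with kernel $\Delta'$ contribute at most
$2^n\rho_2(D)^nG(B)$ to $E$.
\end{proof}

\begin{lem}\label{lem:norm}
$\langle\theta^\flat,\theta^\flat\rangle\le e^{O(gn)}n^{g(n-g)/2}$.
\end{lem}
\begin{proof}
We integrate the bound of Lemma~\ref{lem:point}, for fixed $j$ and $s$.
The pairs $\Delta'\subset\Delta$ form one orbit, whose stabilizer is a
parabolic subgroup with Levi factor
$\GL_s\times\GL_r\times\Sp_{2(g-j)}$.
Put $d^\times A=\det A^{-(s+1)/2}dA$, and similarly for $B$.
After integration over the unipotent radical, and up to a factor
$e^{O(g^2)}$, the measure $d\omega$ becomes
\[
\det A^{-(2g-j+1+r)/2}\,\det B^{-(2g-j+1-s)/2}\,
d^\times A\;d^\times B\;d\omega(Z_2).
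\]
Put $m=n-2g-1\ge3$ and $b=(m+r+2s)/2$.
The integral is then the product of the following three factors.

The first is Siegel's volume of $\Sp_{2(g-j)}(\ZZ)\backslash\HH_{g-j}$.
Up to $e^{O(g^2)}$, it is $\prod_{i=1}^{g-j}\Gamma(i)$, so it is at most
$e^{O(gn)}n^{(g-j)^2/2}$.

The second is $\int\det A^{(m+s)/2}d^\times A$, over the reduced $A$ with
$\det A\le1$.
It is at most Minkowski's Euclidean volume of this set.
Up to $e^{O(g^2)}$, that volume is $\prod_{i=1}^s\Gamma(i/2)$, so it is at
most $e^{O(gn)}n^{s^2/4}$.

The third is $\int\det B^{\,b}\,G(B)\,d^\times B$, over the reduced $B$.
Unfolding the sum over $x$, we see that it equals
\[
e^{O(gn)}\prod_{i=0}^{r-1}\Gamma(b-i/2)\,\zeta(2b-i).
\]
Here $4\le2b-i\le n$. So this factor is at most
$e^{O(gn)}n^{rm/2+r^2/4+rs}$.

The total exponent of $n$ is
\[
\frac{(g-j)^2}{2}+\frac{j^2}{4}+\frac{rs}{2}+\frac{rm}{2}
\le\frac{(g-j)^2}{2}+\frac{3j^2}{8}+\frac{gm}{2}
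\le\frac{g(n-g)}{2}.\qedhere
\]
\end{proof}

\begin{prop}\label{prop:theta}
There is a constant $K_1\ge1$ such that, for $\XX=\Xe_n$ and
$1\le g\le\kappa-2$,
\[
\sum_{\deg f=g}w_f\,|L(\kappa-g,F_f)|\le(K_1n)^{gn/2}.
\]
\end{prop}
\begin{proof}
Let $\deg f=g$, and put $\Lambda_f=\gamma_{n,g}L(\kappa-g,F_f)$.
The function $L\mapsto\langle F_f,\theta_L^{(g)}\rangle$ is orthogonal to
$\ker\Theta_g$, and by (T2) its image under $\Theta_g$ is $\Lambda_fF_f$.
Hence it equals $\Lambda_ff$.
It follows that the $F_f$ are orthogonal, that
$\langle F_f,F_f\rangle=\Lambda_f$, and that
$\langle F_f,\theta\rangle=\Lambda_ff(D_n^+)$.
By Lemma~\ref{lem:trunc} and Bessel's inequality,
$\sum_{\deg f=g}w_f\Lambda_f\le\langle\theta^\flat,\theta^\flat\rangle$.
The result follows from Lemma~\ref{lem:norm} and the lower bound for
$|\gamma_{n,g}|$.
\end{proof}

\section{A density theorem}\label{sec:density}

In this section, we prove the following estimate for both $\Xo_n$ and
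$\Xe_n$.

\begin{thm}\label{thm:density}
There is a constant $K_0$ such that, for $1\le d\le n-2$,
\[
\sum_{d(f)=d}w_f\le(K_0n)^{n(n-1-d)/4}.
\]
\end{thm}

For $d\le2$, this follows from $\sum_fw_f\le n^{n^2/4}$.
Below, $H=3^J$ is the least power of $3$ with $H\ge(K'n)^{n/4}$, for a
constant $K'\ge1$ to be specified.
Thus $H=n^{O(n)}$ and $3n\le J=O(n\log n)$.

\subsection{Coefficients of $L$-functions}

Part (a) of the next lemma is a power sum inequality of Tur\'an's type.

\begin{lem}\label{lem:coef}
Let $d=d(f)$.
\begin{itemize}
\item[\rm(a)] If $d\ge3$, then
$\sum_{j\le J}a_f(3^j)^2\ge e^{-O(n)}H^{d-1}$.
\item[\rm(b)] For $j\le J$, we have $a_f(3^j)^2\le n^{O(n)}H^d$.
If $d>3n/4$, then $a_f(3^j)^2\le e^{O(n)}H^{d-1}$.
\end{itemize}
\end{lem}
\begin{proof}
Let $\alpha$ be an eigenvalue of $c_3(f)$ of largest modulus.
Since the $\pi_i$ are self-dual, $3^{(d-1)/2}\le|\alpha|\le3^{d/2}$.
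The number $a_f(3^j)$ is the complete symmetric function of degree $j$ in
the eigenvalues, which gives the first bound in (b).
If $d>3n/4$, then $|\alpha|=3^{(d-1)/2}$, and all other eigenvalues have
modulus at most $|\alpha|/3$.
Hence $|a_f(3^j)|\le(3/2)^n|\alpha|^j$, which gives the second.

For (a), write $\det(1-c_3(f)x)=(1-\alpha x)P(x)Q(x)$, where $Q$ collects
the eigenvalues of modulus at most $|\alpha|/3$.
The eigenvalues in $P$ come from summands with $d_i\ge d-2$, and from the
two largest values of $l$.
So $\deg P\le2n/(d-2)$, and the absolute values of the coefficients of $P$
have sum at most $(1+|\alpha|)^{\deg P}=e^{O(n)}$.
Write $1/Q(x/\alpha)=\sum_iq_ix^i$. Then
\[
\Bigl|\sum_{i\ge0}q_i\Bigr|\ge(3/4)^n,\qquad
\sum_{i>J}|q_i|\le2^{-J}\sum_{i\ge0}2^i|q_i|\le2^{-J}3^n\le(3/8)^n .
\]
Compare the coefficients of $x^J$ in
\[
P(x)\sum_ja_f(3^j)x^j=\frac{1}{(1-\alpha x)Q(x)} .
\]
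On the right, the coefficient is $\alpha^J\sum_{i\le J}q_i$.
Hence $\max_{j\le J}|a_f(3^j)|\ge e^{-O(n)}|\alpha|^J$.
\end{proof}

In contrast with the single coefficients, the smooth sum
\[
S_f=\sum_{h\ge1}a_f(h)e^{-h/H}
\]
is small unless $L(s,f)$ has a pole.
For $\XX=\Xe_n$, put $R_f=|L(\kappa-g,F_f)|\,H^{n-2g}$ if
$g=\deg f\le\kappa-2$, and $R_f=0$ otherwise.
For $g=0$, we have $f=1$ and $L(s,F_f)=\zeta(s)$.

\begin{lem}\label{lem:smooth}
Let $\XX=\Xe_n$. Let $t$ be a positive integer and $D=(t+4)^2$.
If $n$ is large in terms of $t$, then
\[
S_f^2\le n^{O(n)}\bigl(H^{D+4}+H^{d(f)-2t+1}+R_f\bigr),
\]
where the implied constant does not depend on $t$.
\end{lem}
\begin{proof}
Put $d=d(f)$. We have
\[
S_f=\frac{1}{2\pi i}\int_{\re s=d/2+2}L(s,f)\Gamma(s)H^s\,ds,\qquad
L(s,f)=\prod_i\prod_lL(s+l,\pi_i),
\]
with $l$ as in Theorem~\ref{thm:arthur}.
On this line, $|L(s,f)|\le\zeta(2)^n$. This proves the lemma for $d<D$.

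Let $d\ge D$. We move the line to $\re s=\sigma=d/2-t+1/4$.
For $\re z\ge2$, we have
$|L(z,\pi_i)|^{\pm1}\le\zeta(\re z-1/2)^{n_i}$.
So the factors with $\re(s+l)\ge2$ have product $e^{O(n)}$.
For $-t\le\re z<2$, the functional equation and the
Phragm\'en--Lindel\"of principle give
\[
|L(z,\pi_i)|\le\bigl(C_t(n+|\im z|)\bigr)^{(t+3)n_i},
\]
where $C_t$ depends only on $t$, and $|z-1|\ge1/4$ if $\pi_i=1$.
When $\re s\ge\sigma$, all factors have $\re(s+l)\ge-t$.
Those with $\re(s+l)<2$ come from summands with $d_i>d-2t-3$, with at most
$t+2$ values of $l$ for each.
The sum of their exponents is at most
\[
\frac{(t+2)(t+3)\,n}{d-2t-3}\le n .
\]
Hence, away from the poles of the zeta factors, any subproduct of
$L(s,f)$ satisfies
\begin{equation}\label{eq:convex}
\Bigl|\prod L(s+l,\pi_i)\Bigr|\le(n+|\im s|)^{O(n)}\qquad(\re s\ge\sigma).
\end{equation}
The integral over $\re s=\sigma$ is therefore at most $n^{O(n)}H^\sigma$.

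Suppose that a pole is crossed.
It comes from a zeta factor, so it lies at an integer larger than
$\sigma\ge2$.
By (T3), $g=\deg f\le\kappa-2$.
By (T1), the only summand producing such poles is $1[n-2g-1]$.
So the poles are simple, and they lie at integers $s$ with
$s_0-t\le s\le s_0$, where $s_0=\kappa-g$.
The residue of $L(s,f)$ at such a point is $L(s,F_f)$ times a product of
zeta values which is bounded in terms of $t$.
By (\ref{eq:convex}), $|L(s,F_f)|\le n^{O(n)}$. Moreover,
\[
L(s,F_f)=L(s_0,F_f)\prod_i\prod_{u=s}^{s_0-1}
\frac{L(u-\frac{d_i-1}{2},\pi_i)}{L(u+\frac{d_i+1}{2},\pi_i)},
\]
where $i$ runs over the summands of $\psi(F_f)$.
The numerators are estimated as in (\ref{eq:convex}).
The denominators lie in the region $\re z\ge2$, and their product is at
least $e^{-O(n)}$.
Hence $|L(s,F_f)|\le n^{O(n)}|L(s_0,F_f)|$.
Multiplying the two bounds, we see that the square of the contribution of
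the poles is at most $n^{O(n)}|L(s_0,F_f)|H^{2s_0}=n^{O(n)}R_f$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:density} for even lattices}

Suppose first that $d=d(f)>3n/4$, and write $d=n-1-2g$.
Then $\psi(f)=1[d]\oplus\psi'$, where $\psi'$ has dimension less than
$n/4$.
At $s=\kappa-g$, all factors of the $L$-function of $\psi'$ have argument
at least $n/4$. So this $L$-function has modulus at least $1/2$ there, and
$L(s,f)$ has a pole at $\kappa-g$.
By (T3) and (T1), $\deg f=g$ and $|L(\kappa-g,F_f)|\ge1/2$.
Proposition~\ref{prop:theta} now gives the assertion for $d>3n/4$.

For the remaining $d$, take $K'=K_1$ and put
\[
\mathcal E=\sum_fw_fH^{d(f)} .
\]
The kernels (\ref{eq:B}) are non-negative.
For $j\le J$, we therefore have the pointwise inequality
\[
0\le B_n(3^j)\delta\le e\sum_he^{-h/H}B_n(h)\delta .
\]
Taking norms, we obtain
\[
\sum_fw_f\,a_f(3^j)^2\le e^2\sum_fw_fS_f^2 .
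\]
We have $\sum_fw_f\le H^n$.
By Proposition~\ref{prop:theta} and the choice of $H$, we also have
$\sum_fw_fR_f\le nH^n$.
So Lemmas~\ref{lem:coef}~(a) and~\ref{lem:smooth} give
\[
\mathcal E\le H^{n+2}+n^{O(n)}\sum_fw_fS_f^2
\le n^{O(n)}\bigl(H^{n+D+4}+H^{1-2t}\mathcal E\bigr).
\]
The implied constant does not depend on $t$, and $H\ge n^{n/4}$.
Hence we can fix $t$ so that the coefficient of $\mathcal E$ on the right
is at most $1/2$.
Then $\mathcal E\le n^{O(n)}H^n$, and so
\[
\sum_{d(f)=d}w_f\le n^{O(n)}H^{n-1-d}.
\]
For $d\le3n/4$, the factor $n^{O(n)}$ is absorbed by enlarging the
constant. This proves the theorem for $\Xe_n$, with a constant $K_2\ge1$.
\qed

\subsection{Proof of Theorem~\ref{thm:density} for odd lattices}

Let $n'\in\{n,n+4\}$ be divisible by $8$, and take $K'=2K_2$.
Let $h=3^j\le H$.
The even case in dimension $n'$ and Lemma~\ref{lem:coef}~(b) give
\begin{equation}\label{eq:even}
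\sum_{f\text{ on }\Xe_{n'}}w_f\,a_f(h)^2\le e^{O(n)}H^{n'-2}.
\end{equation}
Indeed, the forms with $d(f)=d$ have total weight at most
$(2^{-n/5}H)^{n'-1-d}$.
For $d\le3n'/4$, the power of $2$ absorbs the loss $n^{O(n)}H$ in
Lemma~\ref{lem:coef}~(b).

We compare the right sides of (\ref{eq:trace}) for $\ZZ^n$ and
$D_{n'}^+$.
For $\ZZ^n$, only the $\gamma\in O_n(\ZZ[1/3])$ contribute.
Extend such a $\gamma$ by the identity to $\gamma'\in O_{n'}(\ZZ[1/3])$.
Adding $\ZZ^{n'-n}$ to the intermediate lattices, and using
$\beta_n\le\beta_{n'}$, we obtain from (\ref{eq:B})
\[
B_n(h)^2(\ZZ^n,\gamma\ZZ^n)\le
h^{n'-n}B_{n'}(h)^2(\ZZ^{n'},\gamma'\ZZ^{n'}).
\]
At the prime $2$, the map $\gamma'$ either preserves or interchanges the
two even neighbors of $\ZZ^{n'}$.
In the second case, we compose it on the right with a coordinate
reflection, which does not change $\gamma'\ZZ^{n'}$.
We thus obtain a map to $O(D_{n'}^+\otimes\ZZ[1/3])$ which is at most
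two-to-one.
Since $\ZZ^{n'}$ and $D_{n'}^+$ agree at the prime $3$, this map preserves
the values of the kernel.
By (\ref{eq:trace}), (\ref{eq:even}) and (\ref{eq:ratio}),
\begin{align*}
\sum_{f\text{ on }\Xo_n}w_f\,a_f(h)^2
&\le e^{O(n)}\frac{\mass(\Xo_n)}{\mass(\Xe_{n'})}\,H^{n'-n}H^{n'-2}\\
&\le e^{O(n)}\bigl(H^2n^{-n/2}\bigr)^{n'-n}H^{n-2}
=e^{O(n)}H^{n-2}.
\end{align*}
By Lemma~\ref{lem:coef}~(a), we have
$\sum_{d(f)=d}w_f\le e^{O(n)}H^{n-1-d}$ for $d\ge3$.
Since $n-1-d\ge1$, the factor $e^{O(n)}$ is absorbed by enlarging the
constant.
\qed

\section{Frames of unimodular lattices and self-dual $\ZZ_k$-codes}
\label{sec:main}

\subsection{Existence of frames}

\begin{prop}\label{prop:mix}
There is a constant $K_3$ such that $\|T_k\delta-1\|^2\le n^{-n/7}$
whenever $k\ge K_3n^2$ is a product of good primes.
\end{prop}
\begin{proof}
Let $\tau_p(f)\ge0$ be the eigenvalue in (\ref{eq:spin}). Then
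\[
\|T_k\delta-1\|^2=\sum_{f\ne1}w_f\prod_p\tau_p(f)^{v_p(k)} .
\]
A summand $\pi_i[d_i]$ contributes to $|\det(1+c_p(f))|$ a factor at most
\begin{equation}\label{eq:block}
\prod_l(1+p^{l+1/2})^{n_i}\le p^{n_id_i+n_id_i(d_i+3)/8}.
\end{equation}
Also $\det(1+c_p(1))\ge p^{n(n-2)/8}$.
Hence, with $d=d(f)$,
\[
\tau_p(f)\le p^{-n(n-d-13)/8}.
\]
Take $K_3=8K_0^2$, with $K_0\ge1$.
For $d\le3n/4$, we have
$k^{(n-d-13)/(n-d-1)}\ge(2K_0n)^2$.
By Theorem~\ref{thm:density}, the forms with $d\le3n/4$ contribute at most
\[
\sum_{d\le3n/4}2^{-n(n-1-d)/4}\le2^{-n^2/20}.
\]

If $d>3n/4$ and $f\ne1$, then $d=n-1-2g$ with $1\le g<n/8$.
The summand $\chi[d]$ contributes at most the part $|l|\le\kappa-g-1$ of
the product $\det(1+c_p(1))=2\prod_{|l|\le\kappa-1}(1+p^l)$.
The rest of that product is at least $p^{g(n-g-1)/2}$.
The other summands of $\psi(f)$ have total dimension $2g+1$, so by
(\ref{eq:block}) they contribute at most $p^{g^2/2+O(g)}$.
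Hence
\[
\tau_p(f)\le p^{-gn/2+g^2+O(g)}\le p^{-gn/3}.
\]
By Theorem~\ref{thm:density}, these forms contribute at most
\[
\sum_{g\ge1}(K_0n)^{gn/2}n^{-2gn/3}\le\tfrac12n^{-n/7}.\qedhere
\]
\end{proof}

The function $T_k\delta$ is a probability density, supported on lattices
which contain a copy of $\sqrt k\,L_\XX$.
The set on which it vanishes has measure at most $\|T_k\delta-1\|^2$.
This leads to our main result.

\begin{thm}\label{thm:main}
There is a constant $K$ with the following property.
Let $n$ be a sufficiently large multiple of $4$, and let $k\ge Kn^2$.
\begin{itemize}
\item[\rm(a)] If $8\mid n$ or $k$ is odd, then the odd unimodular lattices
in dimension $n$ without a $k$-frame have measure at most $n^{-n/7}$.
\item[\rm(b)] If $8\mid n$ and $k$ is even, then the even unimodular
lattices in dimension $n$ without a $k$-frame have measure at most
$n^{-n/7}$.
\end{itemize}
\end{thm}
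\begin{proof}
Since $D_n^+$ has a $2$-frame, Proposition~\ref{prop:mix} applied to $k/2$
gives (b) for $k\ge2K_3n^2$.
The same proposition gives (a) for odd $k\ge K_3n^2$.
By Lemma~\ref{lem:chapman}, (a) follows for all $k\ge4K_3n^2$ which are not
divisible by $8$.

It remains to treat (a) when $8\mid n$ and $8\mid k$.
Choose an odd lattice $L$ according to $\mu$, and choose one of its two
even neighbors $E$ at random.
All even unimodular lattices in dimension $n$ have the same number of odd
neighbors, so $E$ is distributed according to the measure $\mu$ on
$\Xe_n$.
If $E$ has a $(k/4)$-frame, then $L$ has a $k$-frame, because
$2E\subset L$.
So (b) completes the proof, with $K=8K_3$.
\end{proof}

For odd squarefree $k$, the function $T_k\delta$ on $\Xo_n$ is the density
of $A_k(C)$ for a uniformly random self-dual code $C$.
Hence Proposition~\ref{prop:mix} gives the following:

\begin{cor}\label{cor:random}
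Let $k\ge Kn^2$ be odd and squarefree, and let $C$ be a uniformly random
self-dual $\ZZ_k$-code of length $n$.
Then the distribution of the class of $A_k(C)$ is within $n^{-n/14}$ of
$\mu$ in total variation.
\end{cor}

\subsection{Nonexistence of frames}

The order $n^2$ in Theorem~\ref{thm:main} is best possible.

\begin{thm}\label{thm:non}
Let $0<\varepsilon<1$ and $k\le(1-\varepsilon)n^2/(4\pi^2e^3)$.
Then the lattices in $\XX$ which contain a $k$-frame have measure at most
$\exp(-\varepsilon n^2/8+O(n\log n))$.
\end{thm}
\begin{proof}
Each class has measure at most $1/\mass(\XX)$.
By Lemma~\ref{lem:count}, at most $k^{n^2/8+n}$ classes contain a
$k$-frame. The result follows from (\ref{eq:mass}).
\end{proof}

Since $4\pi^2e^3<793$, this applies to all $k\le n^2/800$.

\subsection{Kneser neighbors}

Let $p$ be a good prime.
Start at $L_\XX$, and pass $t$ times to a uniformly random $p$-neighbor in
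the same genus.
Let $\nu_{p,t}$ be the distribution of the resulting class.

\begin{thm}\label{thm:kneser}
Fix $\varepsilon>0$. As $n\to\infty$, the total variation distance between
$\nu_{p,t}$ and $\mu$ tends to
\[
\begin{cases}
0&\text{if }t\ge(1+\varepsilon)\frac n4\log_pn,\\
1&\text{if }t\le(1-\varepsilon)\frac n4\log_pn,
\end{cases}
\]
uniformly in $p$ and $t$.
\end{thm}
\begin{proof}
A lattice has at most $p^n$ neighbors.
So the support of $\nu_{p,t}$ has measure at most $p^{nt}/\mass(\XX)$, and
the second case follows from (\ref{eq:mass}).

One step of the walk has eigenvalue $\lambda_f=\tr c_p(f)/\tr c_p(1)$ on
$f$, and $\tr c_p(1)\ge p^{\kappa-1}$.
If $d=d(f)\le3n/4$, then $|\lambda_f|\le np^{-(n-d-2)/2}$.
If $d=n-1-2g>3n/4$ with $g\ge1$, then
$|\tr c_p(f)|\le p^{-g}\tr c_p(1)+np^{n/8}$, and so
$|\lambda_f|\le p^{-g}(1+np^{1-n/4})$.
In both cases,
\[
\lambda_f^2\le p^{-(1-o(1))(n-1-d)},
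\]
uniformly in $p$ and $f\ne1$.
By Theorem~\ref{thm:density}, the squared distance in $L^2$ between the
density of $\nu_{p,t}$ and $1$ is at most
\[
\sum_{d\le n-2}\bigl((K_0n)^{n/4}p^{-(1-o(1))t}\bigr)^{n-1-d}.
\]
This tends to $0$ in the first case.
\end{proof}

Taking $t=1$, we obtain the following:

\begin{cor}
Let $p\ge n^{(1+\varepsilon)n/4}$ be a prime.
As $n\to\infty$ through multiples of $4$, almost every odd unimodular
lattice in dimension $n$ is isomorphic to a $p$-neighbor of $\ZZ^n$.
For odd primes $p\le n^{(1-\varepsilon)n/4}$, almost none is.
\end{cor}

\subsection{Remarks on the threshold}

Three questions are not settled here.
First, we have not determined the constant $K$.
It is natural to expect that every $K>1/(4\pi^2e^3)$ works for almost all
lattices, but Lemma~\ref{lem:point} loses a factor $e^{O(gn)}$.
Second, when $n\equiv4\pmod8$, Theorem~\ref{thm:main} and
Lemma~\ref{lem:chapman} cover an even $k$ only if its odd part is at least
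$Kn^2$.
Third, our results concern almost all lattices.
We do not know whether every unimodular lattice, and in particular every
optimal one, contains frames of norm $O(n^2)$.

\end{document}
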